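\documentclass[11pt,leqno]{amsart}
\usepackage{amsthm,amsfonts,amssymb,amsmath}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\vt}{\vartheta}
\newcommand{\cL}{\mathcal L}
\newcommand{\cE}{\mathcal E}
\newcommand{\cC}{\mathcal C}
\newcommand{\dd}{\,\mathrm d}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\title[Stability of dynamic cavitation]{Stability and persistence of cavitating waves in nonlinear elastodynamics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the self-similar cavitating waves of Pericak-Spector and Spector, in which a hole opens in a uniformly stretched elastic solid and expands behind a spherical shock. For a general class of isotropic materials we prove that every such wave is nonlinearly asymptotically stable under radial perturbations, with no restriction on the cavity speed or the shock strength. We also prove that a cavity can branch off from any smooth radial motion whose central stretch admits a cavitating wave. The resulting nonuniqueness of entropy solutions holds on an open set of smooth radial data.
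\end{abstract}

\maketitle

\section{Introduction}\label{s:intro}

This paper concerns the \emph{cavitating waves} of nonlinear elastodynamics. These are self-similar motions in which a hole opens at one point of a uniformly stretched solid and grows at constant speed, preceded by a spherical shock. We ask whether they survive perturbation.

Holes in rubber under tension were observed by Gent and Lindley \cite{GL}, and Ball \cite{Ba} explained them as singular equilibria of polyconvex energies. The energetic stability of these equilibria among radial deformations is well understood \cite{Ba,Si}. In dynamics, Pericak-Spector and Spector \cite{PS1,PS2} showed that a body at rest under a large uniform stretch has two evolutions satisfying the entropy inequality: it can stay at rest, or it can cavitate. This is a classical example of nonuniqueness for a physical system of conservation laws \cite{Da}, and the second solution is piecewise smooth with a single Lax shock. Miroshnikov and Tzavaras \cite{MT} extended the construction and proved that the shock is necessary in dimensions two and three. Giesselmann and Tzavaras \cite{GT} studied the energetic cost of opening the cavity. See \cite{GMT} for a survey.

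These constructions solve an ordinary differential equation, and so require an exactly uniform initial state near the point of cavitation. They leave two questions which, as far as we know, have remained open even for radial motions. Does a perturbed cavitating wave exist for all time and return to self-similar form? And can a cavity open from a state that is not uniform, or is the nonuniqueness peculiar to very special data?

We answer both questions affirmatively for radial motions, for every cavitating wave with a precursor shock and in every dimension $d\ge2$. Small perturbations create no further shocks. If they are localized, the cavity radius and the shock position converge to those of a time translate of the wave. Moreover, a cavity can open from any smooth radial motion whose central stretch admits a cavitating wave, and the set of such stretches is open.

There are three difficulties. The wave is not explicit and is far from any constant state, the shock is a free boundary, and the hoop strain is infinite on the cavity surface. All three are handled using the fact that the material behind the shock moves outward. We take as unknown the \emph{delay} with which a particle reaches a given position. This is a partial hodograph transformation, a device used to fix shock fronts by Majda and Thomann \cite{MaT}. Here it also cancels the singular part of the energy, leaving a Weierstrass excess function as in the static field theory of \cite{Si}.

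Time translation then becomes a constant solution of a scalar quadratic eigenvalue problem. A Liouville transformation makes this problem self-adjoint with positive damping, which decides stability without quantitative knowledge of the wave. This generalized Sturm--Liouville technique was developed for hydraulic shocks in \cite{SYZ}, and applied to an equation with a constant null solution in \cite{RYZ}. The Liouville weight also gives a Lyapunov functional, of the kind used in boundary control \cite{BC}, which is robust enough for the nonlinear problem. Weighted energy estimates about a different self-similar shock, in steady flow past a cone, appear in \cite{CXY}.

\medskip

Section~\ref{s:eq} recalls the equations. Section~\ref{s:waves} describes cavitating waves and introduces the delay. The main results are Theorem~\ref{th:spec} on spectral stability, Theorem~\ref{th:main} on nonlinear stability, and Theorem~\ref{th:nuc} on cavitation from nonuniform states, proved in Sections~\ref{s:spec}, \ref{s:nonlin} and~\ref{s:nuc} respectively. Section~\ref{s:disc} lists some open problems, and Appendix~\ref{app:lin} contains a linear existence proof.

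\section{The equations of radial elastodynamics}\label{s:eq}

Let $d\ge2$ and $n=d-1$. A homogeneous isotropic hyperelastic body of unit density moves according to
\begin{equation}\label{full}
\mathbf w_{tt}=\operatorname{div}D\Psi(\nabla\mathbf w),
\end{equation}
where the stored energy $\Psi$ is a smooth symmetric function $\Phi(v_1,\dots,v_d)$ of the principal stretches $v_i>0$. For a radial motion $\mathbf w(x,t)=w(R,t)\,x/R$, $R=|x|$, the stretches are $a=w_R$ and, with multiplicity $n$, $b=w/R$. With $W(a,b)=\Phi(a,b,\dots,b)$, system \eqref{full} becomes
\begin{equation}\label{rad}
R^nw_{tt}=(R^nW_a)_R-R^{n-1}W_b .
\end{equation}
This is the Euler--Lagrange equation of $\iint(\frac12w_t^2-W)R^n\dd R\dd t$. It is invariant under the scaling $w\mapsto h^{-1}w(hR,ht)$.

The dilatation and the radial Cauchy stress are
\[
v=ab^n,\qquad T(v,b)=b^{-n}W_a(vb^{-n},b).
\]
We assume throughout:
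\begin{enumerate}
\item[(H1)] $W_{aa}>0$ and $W_{aaa}<0$.
\item[(H2)] As $b\to\infty$, $T(\cdot,b)$ converges in $C^\infty_{\rm loc}(0,\infty)$ to a function $T_\infty$ with $T_\infty'>0$, and $T_b(\cdot,b)$ stays locally bounded.
\end{enumerate}
The wave speed is $c=W_{aa}^{1/2}=b^nT_v^{1/2}$. For example, (H1)--(H2) hold for
\begin{equation}\label{example}
\Phi=\sum_i\Gamma(v_i)+\Upsilon(v_1\cdots v_d),\qquad
\Gamma''\ge0\ge\Gamma''',\quad \Upsilon''>0>\Upsilon''',
\end{equation}
with $\Gamma\in C^\infty[0,\infty)$ and $\Upsilon\in C^\infty(0,\infty)$, since then $T=b^{-n}\Gamma'(vb^{-n})+\Upsilon'(v)$. The choice $\Gamma(a)=a^2/2$ gives the compressible neo-Hookean materials of \cite{PS1}.

\begin{definition}\label{d:motion}
A \emph{cavitating motion} is a continuous function $w$ together with a $C^1$ front $R=r(t)>0$, with the following properties.
\begin{enumerate}
\item On each side of the front and up to it, for $R>0$, the first derivatives of $w$ are locally Lipschitz, $w_R>0$, and \eqref{rad} holds almost everywhere.
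\item The functions $w,w_t,v$ extend continuously to $R=0$, where $w>0$, $v>0$ and $T_\infty(v)=0$. Thus there is a traction-free cavity of radius $w(0,t)$.
\item The Rankine--Hugoniot and Lax conditions hold:
\begin{equation}\label{RH}
[w_t]+r'[a]=0,\qquad r'[w_t]+[W_a]=0,\qquad c_+<r'<c_- .
\end{equation}
Here $+$ denotes the outer side of the front and $[f]=f_+-f_-$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{l:weak}
A cavitating motion for which $R^n(|W|+|W_b|)$ is locally integrable up to $R=0$ is a weak solution of \eqref{full}. It satisfies the entropy inequality for the mechanical energy, with strict dissipation on the front.
\end{lemma}

\begin{proof}
The quantity $R^nW_a=w^nT$ tends to $0$ with $R$. Hence the stress is locally integrable, and the fluxes of momentum and energy through small spheres about the origin vanish in the limit. Energy is conserved off the front. By \eqref{RH}, its production per unit area of the front is
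\[
-r'\Big([W]-\tfrac12\big((W_a)_++(W_a)_-\big)[a]\Big).
\]
This is negative, because $W_a$ is strictly concave in $a$ and $c_+<c_-$ forces $[a]>0$.
\end{proof}

\section{Cavitating waves}\label{s:waves}

\subsection{Profiles}

\begin{definition}\label{d:wave}
A \emph{cavitating wave} with stretch $\lambda$ is a cavitating motion
\[
\bar w(R,t)=t\varphi(s),\qquad s=R/t,\qquad r(t)=\sigma t,
\]
such that $\varphi(s)=\lambda s$ for $s\ge\sigma$, the wave speed satisfies $\bar c(s)>s$ behind the front, and the integrability condition of Lemma~\ref{l:weak} holds. We write $\cC$ for the set of stretches that admit a cavitating wave.
\end{definition}

These are the solutions constructed in \cite{PS1,MT}. For three-dimensional neo-Hookean materials, under growth conditions on $\Upsilon$, they exist for all sufficiently large $\lambda$ \cite{PS1,GMT}. The class \eqref{example} is treated in \cite{MT}. We need these results only to know that $\cC$ is not empty.

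From now on a cavitating wave is fixed, and constants may depend on it. On $(0,\sigma]$ we set
\[
\bar u=\varphi-s\varphi',\qquad \bar b=\varphi/s,\qquad \bar v=\varphi'\,\bar b^{\,n},
\]
so that $\bar u$ is the velocity. Values at $\sigma$ are limits from the left.

\begin{lemma}\label{l:pos}
The profile is smooth on $(0,\sigma]$. The velocity $\bar u$ is continuous and positive on $[0,\sigma]$, with $\bar u(0)=\varphi(0)$.
\end{lemma}

\begin{proof}
Equation \eqref{rad} gives
\[
s(s^2-\bar c^{\,2})\varphi''=(a-b)W_{ab}+nW_a-W_b,\qquad (a,b)=(\varphi',\bar b),
\]
and smoothness follows from $\bar c>s$. By the symmetry of $\Phi$, the right side vanishes when $a=b$. It is therefore a smooth multiple of $a-b=-\bar u/s$. Since $\bar u'=-s\varphi''$, the function $\bar u$ solves a homogeneous linear first-order equation, so it has a strict sign or vanishes identically. As $\bar b'=-\bar u/s^2$ and $\bar b\to\infty$ at $0$, it is positive. Finally $\varphi'=\bar v\,\bar b^{-n}\to0$ at $0$.
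\end{proof}

We use the mass coordinate $y=s^d/d\in[0,Y]$, where $Y=\sigma^d/d$, and the coefficients
\begin{equation}\label{coef}
\begin{gathered}
k=s^d,\qquad \alpha=\bar u^2,\qquad
\gamma=\alpha s^{2n}(\bar c^{\,2}-s^2)=\alpha\big(\varphi^{2n}T_v(\bar v,\bar b)-k^2\big),\\
\rho=\alpha+\frac{k^2\alpha^2}{\gamma},\qquad
\kappa(y)=\int_0^y\frac{k\alpha}{\gamma},\qquad
\omega=e^{n\kappa},\qquad \beta=(k\alpha)(Y)>0 .
\end{gathered}
\end{equation}
By Lemma~\ref{l:pos} and (H2), the functions $\alpha,\gamma,\rho,\omega$ are continuous and positive on the closed interval $[0,Y]$. We will never differentiate $\alpha$, $\gamma$ or $\rho$ in $y$.

\subsection{The delay}\label{s:delay}

Fix $\sigma_1$ with $c(\lambda,\lambda)<\sigma_1<\sigma$. By a \emph{weight} we mean one of the functions
\begin{equation}\label{weights}
m(\tau)=\min(1,e^{\tau}),\qquad m(\tau)=\min(1,e^{-\theta\tau})\quad(0\le\theta<2).
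\end{equation}
The case $\theta=0$ is $m\equiv1$. A disturbance ahead of the front will be described by a function $q$ on $\{t>0,\ 0\le R\le2\sigma t\}$ such that
\begin{equation}\label{qbound}
q=0\ \text{ for }R\le\sigma_1t,\qquad
|\partial_R^i\partial_t^lq|\le\eps\,m(\log t)\,t^{1-i-l}\quad(i+l\le5).
\end{equation}

We describe the motion behind the front by a small function $\vt(\tau,y)$, $0\le y\le Y$, through
\begin{equation}\label{hodo}
R=e^\tau s,\qquad t=e^\tau(1-\vt),\qquad w=e^\tau\varphi(s)+q(R,t).
\end{equation}
Equivalently,
\begin{equation}\label{delay}
w(R,t)=\bar w(R,t-\chi)+q(R,t),\qquad \chi=-e^\tau\vt,
\end{equation}
and $\chi$ is the delay. Lemma~\ref{l:pos} says precisely that $(\tau,s)\mapsto(e^\tau s,e^\tau\varphi(s))$ is a change of variables. The cavity is $y=0$. The line $y=Y$ is the curve on which $w=\lambda R+q$, and it will be the front.

Put
\[
Z=\vt_\tau+\vt,\qquad S=\vt_y,\qquad j=Z-kS .
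\]
Then $t_\tau=e^\tau(1-Z)$, and along a level set of $t$ we have $\mathrm d\log R/\mathrm d\log s=(1-j)/(1-Z)$. So for small $(\vt,Z,S)$, the map $(\tau,y)\mapsto(R,t)$ is a bijection onto a region $\{0\le R\le r(t)\}$, with
\begin{equation}\label{speed}
r'=\frac{\sigma}{1-Z(\tau,Y)} .
\end{equation}
The chain rule gives
\begin{equation}\label{chain}
\begin{gathered}
\hat u:=w_t-q_t=\frac{\bar u}{1-j},\qquad
\hat a:=w_R-q_R=\varphi'+s^n\hat uS,\\
\hat v:=\hat a\,\bar b^{\,n}=\bar v+\varphi^n\hat uS,\qquad
R^n\dd R\dd t=e^{(d+1)\tau}(1-j)\dd y\dd\tau .
\end{gathered}
\end{equation}

\subsection{Removal of the singular terms}

Using \eqref{chain}, we split the Lagrangian as
$(1-j)(\frac12w_t^2-W)=\cL_0+\cL_1+\ell$, where
\begin{align*}
\cL_0&=\frac{\alpha j^2}{2(1-j)}-(1-j)\int_{\bar v}^{\hat v}\big(T(v,\bar b)-T(\bar v,\bar b)\big)\dd v,\\
\cL_1&=(1-j)\Big(\hat uq_t+\tfrac12q_t^2-W(\hat a+q_R,\bar b+q/R)+W(\hat a,\bar b)\Big),\\
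\ell&=\alpha-(1-j)\big(\tfrac12\alpha+W(\varphi',\bar b)\big)-T(\bar v,\bar b)\varphi^n\bar uS .
\end{align*}
Only $\ell$ can be unbounded at the cavity. It is affine in $(Z,S)$, so its contribution to the Euler--Lagrange equation does not depend on $\vt$. That contribution is zero, because $\vt=0$ is a solution when $q=0$ and $\cL_0$ vanishes to second order there.

Euler--Lagrange equations are preserved by a change of coordinates on the graph of the solution. Hence \eqref{rad} is equivalent to the equation for $e^{(d+1)\tau}\cL$, where $\cL(\tau,y,\vt,Z,S)=\cL_0+\cL_1$, namely
\begin{equation}\label{EL}
(\partial_\tau+d)\cL_Z+\partial_y\cL_S=\cL_\vt .
\end{equation}

By (H2), $\cL_0$ and all its derivatives in $(Z,S)$ are continuous up to $y=0$, and
\[
\cL_0=\tfrac12\alpha Z^2-k\alpha ZS-\tfrac12\gamma S^2+O(|Z|^3+|S|^3).
\]
The term $\cL_1$ vanishes near $y=0$. By \eqref{qbound}, it and its derivatives in $(\tau,\vt,Z,S)$ up to order four are $O(\eps m(\tau))$. Since $\gamma>0$, we can therefore replace $S$ by
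\[
X=-\cL_S
\]
when $\eps$ and the unknowns are small. Set $V=(X,Z)^T$ and $H(\tau,y,\vt,V)=\cL+XS$. Then $H_X=S$, $H_Z=\cL_Z$ and $H_\vt=\cL_\vt$. Moreover $H=H_0(y,V)+H_1$, where
\begin{equation}\label{H0}
\begin{gathered}
H_0=\tfrac12\alpha Z^2+\frac{(X-k\alpha Z)^2}{2\gamma}+O(|V|^3)
=\tfrac12V\cdot A_0V+O(|V|^3),\\
A_0=\begin{pmatrix}1/\gamma&-\kappa'\\-\kappa'&\rho\end{pmatrix}.
\end{gathered}
\end{equation}
The matrix $A_0$ is uniformly positive definite, and $H_0$ is smooth in $V$ uniformly in $y$. The function $H_1$ and its derivatives in $(\tau,\vt,V)$ up to order four are $O(\eps m(\tau))$.

Combining \eqref{EL} with the identity $Z_y=(\partial_\tau+1)S$, we obtain
\begin{equation}\label{sys}
(\partial_\tau+\Lambda)H_V-\begin{pmatrix}0\\H_\vt\end{pmatrix}=JV_y,\qquad
\vt_\tau+\vt=Z,
\end{equation}
where $\Lambda=\left(\begin{smallmatrix}1&0\\0&d\end{smallmatrix}\right)$ and $J=\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$.

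\subsection{Boundary conditions}

At $y=0$ we have $k=0$ and $X=\varphi(0)^dT_\infty(v)$. So the cavity is traction-free exactly when $X=0$ there.

At $y=Y$, with outer state $\lambda R+q$, the first jump condition in \eqref{RH} follows from the continuity of $w$. The second is then equivalent to
\[
\hat u^2-\big(W_a(\hat a+q_R,b)-W_a(\lambda+q_R,b)\big)(\hat a-\lambda)=0,\qquad b=\lambda+q/R .
\]
For the wave itself, $\bar u=\sigma(\lambda-\varphi')$ and $[W_a]=\sigma^2[a]$ at $s=\sigma$. When $q=0$, the linear part of the left side is thus
\[
\alpha\big(2j+(\bar c^{\,2}+\sigma^2)\sigma^{n-1}S\big)=\sigma^{-d}(2\beta Z+\gamma S)=\sigma^{-d}(X+\beta Z).
\]
By the implicit function theorem, the boundary conditions take the form
\begin{equation}\label{bc}
X=0\ \text{ at }y=0,\qquad X=B(\tau,\vt,Z)\ \text{ at }y=Y .
\end{equation}
Here $B=B_0(Z)+B_1$, with $B_0$ smooth, $B_0=-\beta Z+O(Z^2)$, and $B_1$ obeying the same bounds as $H_1$.

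\begin{lemma}\label{l:back}
Let $\eps$ be small, and let $(\vt,V)$ be a small, locally Lipschitz solution of \eqref{sys}--\eqref{bc} with $\vt_y=H_X$. Suppose that, on some time interval, $\lambda R+q$ agrees near the front with a classical solution $w^+$ of \eqref{rad}. Then the function $w$ of \eqref{hodo}, continued by $w^+$ beyond the front, is a cavitating motion on that interval, and Lemma~\ref{l:weak} applies to it.
\end{lemma}

\begin{proof}
The computations above are reversible, and the strict inequalities in Definition~\ref{d:motion} persist by smallness. Near the cavity we have $b=\bar b$, and $v-\bar v$ is small. At fixed $b$, the $v$-derivatives of $W$ and $W_b$ are $T$ and $T_b+n(T+vT_v)/b$, both bounded by (H2). So $W$ and $W_b$ differ from their values on the wave by bounded amounts, and integrability follows from \eqref{chain}.
\end{proof}

The constraint $\vt_y=H_X$ is propagated, because \eqref{sys} implies
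\begin{equation}\label{constraint}
(\partial_\tau+1)(\vt_y-H_X)=0 .
\end{equation}

\section{Spectral and linear stability}\label{s:spec}

\subsection{Eigenvalue equations}

Take $q=0$ and linearize about $\vt=0$. By \eqref{delay}, a solution $e^{(\nu-1)\tau}\vt(y)$ corresponds to the perturbation $t^\nu\bar u\,\vt$ of $\bar w$. Since $\bar w$ has size $t$, a relative growth would require $\Re\nu>1$. The linearized equations are
\begin{equation}\label{eig}
\begin{gathered}
X=\gamma\vt'+\nu k\alpha\vt,\qquad X'=(\nu+n)(\nu\rho\vt-\kappa'X),\\
X(0)=0,\qquad X(Y)=-\nu\beta\vt(Y).
\end{gathered}
\end{equation}
We call $\nu\in\mathbb C$ an \emph{eigenvalue} if \eqref{eig} has a nonzero solution with $\vt,X\in H^1(0,Y)$. Time translation gives the eigenvalue $\nu=0$, with $\vt$ constant.

As in \cite{SYZ,RYZ}, we remove the non-self-adjoint first-order term by a Liouville transformation. With $\psi=e^{\nu\kappa}\vt$ we have $\gamma\psi'=e^{\nu\kappa}X$, and \eqref{eig} becomes
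\begin{equation}\label{SL}
(\omega\gamma\psi')'=\nu(\nu+n)\,\omega\rho\psi,\qquad
\psi'(0)=0,\qquad (\gamma\psi')(Y)=-\nu\beta\psi(Y).
\end{equation}

\begin{theorem}\label{th:spec}
For every cavitating wave, each eigenvalue other than $0$ has negative real part, and each nonreal eigenvalue satisfies $\Re\nu<-(d-1)/2$. The only eigenfunctions for $\nu=0$ come from time translation.
\end{theorem}

\begin{proof}
Multiplying \eqref{SL} by $\bar\psi$ and integrating gives
\[
I_2\nu^2+(nI_2+I_1)\nu+I_0=0,
\]
where $I_2=\int\omega\rho|\psi|^2>0$, $I_1=\beta\omega(Y)|\psi(Y)|^2$ and $I_0=\int\omega\gamma|\psi'|^2\ge0$. We have $I_1>0$, since otherwise $\psi$ would have zero Cauchy data at $Y$. Real roots of this quadratic are nonpositive, and nonreal roots have real part $-n/2-I_1/(2I_2)$. If $\nu=0$, then $I_0=0$ and $\psi$ is constant.
\end{proof}

\subsection{A Lyapunov functional}

The translation mode has $V=0$, so it does not obstruct the decay of $V$. We now prove that decay in a form that tolerates variable coefficients. For $U=(X,Z)^T$, consider
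\begin{equation}\label{lin}
AU_\tau+\Lambda A_0U-JU_y=F,\qquad X|_{y=0}=0,\qquad (X+\beta Z)|_{y=Y}=g,
\end{equation}
where $A(\tau,y)$ is a real symmetric matrix, measurable in $y$. We write $\|\cdot\|$ for the norm of $L^2(0,Y)$. A solution is called \emph{strong} if $\|U\|$, $\|U_\tau\|$ and $\|U_y\|$ are locally bounded in $\tau$.

\begin{lemma}\label{l:lyap}
There are $\delta\in(0,1)$ and $\eta_0,c_0,C>0$ with the following property. If $|A-A_0|+|A_\tau|\le\eta_0$, there is a quadratic form $\cE$, depending on $\tau$ and uniformly equivalent to $\|U\|^2$, such that every strong solution of \eqref{lin} satisfies
\begin{equation}\label{lyap}
\frac{\mathrm d\cE}{\mathrm d\tau}+2(1+\delta)\cE+c_0|U(\tau,Y)|^2\le C\big(\|F\|^2+|g|^2\big).
\end{equation}
\end{lemma}

\begin{proof}
Write $AU=(P,Q)^T$ and $\tilde F=F+(A_\tau+A-A_0)U$. Since $\omega'=n\kappa'\omega$, the equations read
\begin{equation}\label{PQ}
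P_\tau+P=Z_y+\tilde F_1,\qquad
Q_\tau+Q+n\rho Z=\omega^{-1}(\omega X)_y+\tilde F_2 .
\end{equation}
Below, $\mathcal R$ stands for any term bounded by $C(\eta_0\|U\|^2+\|F\|\,\|U\|)$.

Let $E=\frac12\int\omega\,U\cdot AU\dd y$. Multiplying \eqref{PQ} by $\omega X$ and $\omega Z$, adding and integrating, we find
\begin{equation}\label{E}
E'+2E+n\int\omega\rho Z^2\dd y+\beta\omega(Y)Z(Y)^2=\omega(Y)Z(Y)g+\mathcal R .
\end{equation}

To obtain extra damping of $X$ we add a compensating term, in the spirit of \cite{SK}. Let $I(y)=\int_y^YP$ and $K=\int\omega QI\dd y$. By \eqref{PQ}, $I_\tau+I=Z(Y)-Z+\int_y^Y\tilde F_1$. As $X(0)=I(Y)=0$, integration by parts gives
\[
K'+2K=\int\omega XP\dd y-n\int\omega\rho ZI\dd y+\int\omega Q\,(Z(Y)-Z)\dd y+\mathcal R .
\]
Now $P=X/\gamma-\kappa'Z+O(\eta_0|U|)$, and $\|I\|+\|Q\|\le C\|U\|$. Young's inequality therefore gives, for some $c_1>0$,
\begin{equation}\label{K}
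K'+2K\ge c_1\|X\|^2-C\big(\|Z\|^2+Z(Y)^2\big)+\mathcal R .
\end{equation}

Set $\cE=E-\delta_0K$ with $\delta_0>0$ small. Then $\cE$ is equivalent to $\|U\|^2$. From \eqref{E}, \eqref{K} and $X(Y)=g-\beta Z(Y)$ we get, for some $c_2>0$,
\[
\cE'+2\cE+c_2\big(\|U\|^2+|U(Y)|^2\big)\le C|g|^2+\mathcal R .
\]
For small $\eta_0$, one more use of Young's inequality yields \eqref{lyap}.
\end{proof}

\begin{remark}
Applying \eqref{lyap} with $A=A_0$ to the real and imaginary parts of a mode shows that every nonzero eigenvalue satisfies $\Re\nu\le-\delta$.
\end{remark}

\subsection{Weighted estimates}

From now on we require $\theta<1+\delta$ in \eqref{weights}, and constants may depend on $\theta$. Define
\begin{gather*}
N(F,g)=\sup_\tau\frac{\|F(\tau)\|+\|g\|_{L^2(\tau-1,\tau)}}{m(\tau)},\qquad
N_0(U)=N\big(U,U(\cdot,Y)\big),\\
N_2(U)=\sum_{i\le2}N_0(\partial_\tau^iU)+\sum_{i\le1}\sup_\tau\frac{\|\partial_\tau^iU_y(\tau)\|}{m(\tau)} .
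\end{gather*}
The boundary value of $\partial_\tau^iU$ means $\partial_\tau^i(U(\cdot,Y))$. Sobolev embedding in $y$ gives
\begin{equation}\label{sob}
|U|+|U_\tau|\le Cm(\tau)N_2(U).
\end{equation}

\begin{proposition}\label{p:lin}
\begin{enumerate}
\item Under the hypothesis of Lemma~\ref{l:lyap}, a strong solution of \eqref{lin} with $\|U\|$ bounded satisfies $N_0(U)\le CN(F,g)$. This holds on $\R$ and on every half-line $(-\infty,\tau_1]$.
\item There is $\eta\in(0,\eta_0]$ such that, if $|A-A_0|+|A_\tau|\le\eta$ and $\|A_{\tau\tau}\|\le\eta$, then \eqref{lin} has a solution on $\R$ with
\begin{equation}\label{high}
N_2(U)\le C\sum_{i\le2}N(\partial_\tau^iF,\partial_\tau^ig)
\end{equation}
whenever the right side is finite.
\end{enumerate}
\end{proposition}

\begin{proof}
For $\tau'\le\tau$ we have $m(\tau')\le e^{\theta(\tau-\tau')}m(\tau)$, where we take $\theta=0$ for the first weight in \eqref{weights}. Since $\theta<1+\delta$, integrating \eqref{lyap} from $-\infty$ gives $\cE(\tau)\le Cm(\tau)^2N(F,g)^2$. Integrating it over $(\tau-1,\tau)$ then bounds the boundary values. This proves (1). Part (2) is proved in Appendix~\ref{app:lin}.
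\end{proof}

\section{Nonlinear stability}\label{s:nonlin}

\subsection{The forced problem}

We first solve \eqref{sys}--\eqref{bc} for all $\tau\in\R$, with source terms. An initial surface $t=1$ will be a curve $\tau=\tau_0(y)$, so we also allow the substitution $\tau\mapsto\tau+\tau_0(y)$ that straightens it. This leads to
\begin{equation}\label{forced}
\begin{gathered}
\partial_\tau\big(H_V+\tau_0'JV\big)+\Lambda H_V-\begin{pmatrix}0\\H_\vt\end{pmatrix}-JV_y=F_*,\qquad
\vt_\tau+\vt=Z+f_*,\\
X|_{y=0}=0,\qquad (X-B)|_{y=Y}=g_*,
\end{gathered}
\end{equation}
where the first argument of $H$ and $B$ is $\tau+\tau_0(y)$.

\begin{proposition}\label{p:forced}
Assume \eqref{qbound}, $\|\tau_0\|_{W^{1,\infty}}\le\eps$, and
\[
\sum_{i\le2}\big(\|\partial_\tau^iF_*\|+\|\partial_\tau^if_*\|_{H^1}+|\partial_\tau^ig_*|\big)\le\eps\,m(\tau).
\]
If $\eps$ is small, then \eqref{forced} has a solution on $\R\times[0,Y]$ with $N_2(V)+\sup|\vt|\le C\eps$. On $\R$, or on any half-line $(-\infty,\tau_1]$, it is the only solution for which $\sup(|\vt|+|V|+|V_\tau|)$ is below a fixed positive constant.
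\end{proposition}

\begin{proof}
Let $\mathcal B=\{V:N_2(V)\le M\eps\}$, where $M\ge1$ will be fixed and then $\eps$ taken small. By weak compactness, $\mathcal B$ is complete for the norm $N_0$. Given $V\in\mathcal B$, set
\begin{equation}\label{theta}
\vt(\tau)=\int_{-\infty}^\tau e^{\tau'-\tau}(Z+f_*)(\tau')\dd\tau' .
\end{equation}
By \eqref{sob}, the quantities $|\vt|$, $|\vt_\tau|$, $|\vt_{\tau\tau}|$ and $\|\vt_{\tau\tau\tau}\|$ are $O(M\eps)$. Define
\begin{align*}
A[V]&=H_{VV}+\tau_0'J,\\
F[V]&=F_*+\Lambda(A_0V-H_V)+(0,H_\vt)^T-H_{V\tau}-H_{V\vt}\vt_\tau,\\
g[V]&=g_*+(B+\beta Z)|_{y=Y},
\end{align*}
where subscripts on $H$ denote partial derivatives. Problem \eqref{forced} says that $U=V$ solves \eqref{lin} with these coefficients and sources.

The matrix $A[V]$ is symmetric, and $|A-A_0|+|A_\tau|+\|A_{\tau\tau}\|\le CM\eps$. In $F[V]$ and $g[V]$, the terms coming from $H_0$ and $B_0$ vanish quadratically at $V=0$, and all other terms carry a factor $\eps m$. After at most two $\tau$-derivatives, each product contains at most one factor $V_{\tau\tau}$ or $\vt_{\tau\tau\tau}$, and $\vt_{\tau\tau\tau}$ does not occur on the boundary. We estimate that factor in $L^2$ and the others pointwise. Since $m\le1$, this gives
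\[
\sum_{i\le2}N\big(\partial_\tau^iF[V],\partial_\tau^ig[V]\big)\le C(\eps+M^2\eps^2),
\]
with $C$ independent of $M$ as long as $M\eps$ is small. By Proposition~\ref{p:lin}, the solution map $V\mapsto U$ of \eqref{lin} is well defined, and it sends $\mathcal B$ into itself if $M$ is large and $\eps$ is small.

Let $V,\tilde V\in\mathcal B$ have images $U,\tilde U$. Then $U-\tilde U$ solves \eqref{lin} with matrix $A[V]$ and sources
\[
F=F[V]-F[\tilde V]-(A[V]-A[\tilde V])\tilde U_\tau,\qquad g=g[V]-g[\tilde V].
\]
The dependence on $\vt$ occurs only through $H_1$ and $B_1$. So both sources are bounded pointwise by
\[
CM\eps\big(|V-\tilde V|+m\,|\vt-\tilde\vt|\big).
\]
By \eqref{theta}, $\|\vt-\tilde\vt\|+|(\vt-\tilde\vt)(\tau,Y)|\le CN_0(V-\tilde V)$. Proposition~\ref{p:lin}(1) now gives $N_0(U-\tilde U)\le CM\eps\,N_0(V-\tilde V)$, so the map is a contraction.

The same difference estimate, with $m\equiv1$, applies to any two solutions with $|\vt|+|V|+|V_\tau|$ uniformly small, on $\R$ or on a half-line. This proves uniqueness.
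\end{proof}

\subsection{Initial data}

We perturb the wave at $t=1$. Fix $\theta\in[0,1+\delta)$ and $m(\tau)=\min(1,e^{-\theta\tau})$. The data ahead of the front are taken to be restrictions of functions $(w_0^+,w_1^+)$ on $[\sigma_1,\infty)$ satisfying
\begin{equation}\label{ext}
\sum_{i\le6}R^{i-1}|\partial_R^i(w_0^+-\lambda R)|+\sum_{i\le5}R^i|\partial_R^iw_1^+|\le\eps R^{-\theta}.
\end{equation}

\begin{lemma}\label{l:ext}
For small $\eps$, the data \eqref{ext} determine a solution $w^+$ of \eqref{rad} on $\{t\ge1,\ R\ge\sigma_1t\}$, with
$|\partial_R^i\partial_t^l(w^+-\lambda R)|\le C\eps R^{1-i-l-\theta}$ for $i+l\le5$.
\end{lemma}

\begin{proof}
Fix $\sigma_0\in(c(\lambda,\lambda),\sigma_1)$. For $(R_0,t_0)$ in the region, the triangle
\[
\{1\le t\le t_0,\ |R-R_0|\le\sigma_0(t_0-t)\}
\]
lies in the region, and on it $1-\sigma_0/\sigma_1\le R/R_0\le2$. Rescale by $R_0$. We obtain a strictly hyperbolic equation with smooth coefficients, on a time interval of length at most $1/\sigma_1$, with data within $C\eps R_0^{-\theta}$ of the equilibrium $(\lambda R,0)$ in $H^6\times H^5$. On a fixed time interval, sufficiently small data give a unique solution, bounded in the same norm by a multiple of the data \cite{Ka}. Sobolev embedding and the equation give the pointwise bounds. The local solutions agree on overlaps by finite speed of propagation.
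\end{proof}

Fix a smooth function $\zeta$ equal to $0$ on $(-\infty,\sigma_1]$ and to $1$ near $[\sigma,\infty)$. For $t\ge1$ put
\begin{equation}\label{qdef}
q=\zeta(R/t)\,(w^+-\lambda R).
\end{equation}
Extend $q$ in the variables $(R/t,t)$ so that it vanishes for $t\le1/2$. Then \eqref{qbound} holds with $C\eps$ in place of $\eps$.

Behind the front we prescribe $(w,w_t)=(w_0,w_1)$ on $(0,r_0]$, with $w_0(r_0)=w_0^+(r_0)$. Because the hoop strain is infinite at the cavity, we measure these data in the variables of Section~\ref{s:delay}. That is, we write the graph of $w_0-q(\cdot,1)$ as a curve $\tau=\tau_0(y)$, on which $\vt=1-e^{-\tau_0}$. Then \eqref{chain} determines $Z$ and $S$, hence $V=V^0(y)$, on this curve. Differentiating along the graph gives
\begin{equation}\label{slope}
\tau_0'=\frac{S}{1-Z}.
\end{equation}
After straightening the curve to $\tau=0$, equations \eqref{forced} without sources determine the formal derivatives $V^i=\partial_\tau^iV|_{\tau=0}$, $i=1,2$, and likewise those of $\vt$.

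\begin{definition}\label{d:data}
The data are \emph{admissible of size $\eps$} if \eqref{ext} holds,
\[
\|\tau_0\|_{W^{1,\infty}}+\sum_{i\le2}\|V^i\|_{H^1(0,Y)}\le\eps,
\]
and the boundary conditions \eqref{bc} hold formally at $\tau=0$, together with their first two $\tau$-derivatives.
\end{definition}

\begin{remark}
Any small smooth perturbation of $(\bar w,\bar w_t)(\cdot,1)$ supported in a fixed compact subset of $(0,\sigma)\cup(\sigma,\infty)$ is admissible for every $\theta$, with size controlled by its $C^6\times C^5$ norm. Indeed, $\tau_0$ and the $V^i$ then vanish near $y=0$ and $y=Y$, and elsewhere the coefficients are smooth. The definition also allows the cavity radius, the cavity speed, and the position and strength of the shock to be perturbed.
\end{remark}

\subsection{Asymptotic stability}

\begin{theorem}\label{th:main}
Assume {\rm(H1)--(H2)}, and let $\bar w$ be any cavitating wave. Let $\delta>0$ be given by Lemma~\ref{l:lyap}, and let $0\le\theta<1+\delta$, $\theta\ne1$. There are $\eps_0,C>0$ such that admissible data of size $\eps\le\eps_0$ give rise to a cavitating motion $w$ for all $t\ge1$. It is an entropy solution of \eqref{full} and has the following properties.
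\begin{enumerate}
\item There are a number $t_*$ with $|t_*|\le C\eps$, equal to $0$ if $\theta<1$, and a delay $\chi(R,t)$ defined for $R\le r(t)$, such that
\[
|\chi-t_*|\le C\eps\,t^{1-\theta},\qquad r(t)=\sigma\big(t-\chi(r(t),t)\big).
\]
\item Behind the front, with $s=R/(t-\chi)\in[0,\sigma]$,
\[
t^{-1}|w-(t-\chi)\varphi(s)|+|w_t-\bar u(s)|+|v-\bar v(s)|+|r'-\sigma|\le C\eps\,t^{-\theta}.
\]
\item Ahead of the front,
\[
R^{-1}|w-\lambda R|+|w_t|+|w_R-\lambda|\le C\eps R^{-\theta}.
\]
\end{enumerate}
In particular,
\[
|w(0,t)-\varphi(0)(t-t_*)|+|r(t)-\sigma(t-t_*)|\le C\eps\,t^{1-\theta},
\]
which tends to $0$ when $\theta>1$. The motion is unique among those given by locally Lipschitz solutions of \eqref{sys}--\eqref{bc}.
\end{theorem}

\begin{proof}
We convert the initial data into sources acting in the past. Let $(\vt^{\rm a},V^{\rm a})$ be the second-order Taylor polynomial in $\tau$ formed from the formal derivatives, multiplied by a cutoff equal to $1$ near $0$ and supported in $[-1,1]$. It satisfies $X^{\rm a}=0$ at $y=0$. Its residuals in the other equations of \eqref{forced}, without sources, vanish for $\tau\le-1$. On $[-1,0]$ they are $O(\eps)$ with two $\tau$-derivatives, in the norms of Proposition~\ref{p:forced}. By Definition~\ref{d:data}, they vanish at $\tau=0$ together with their first derivatives.

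Let $(F_*,f_*,g_*)$ equal these residuals for $\tau<0$ and zero for $\tau\ge0$. Proposition~\ref{p:forced} applies, with $C\eps$ in place of $\eps$, and gives a solution with $|V|+|V_\tau|\le C\eps m(\tau)$. By uniqueness on $(-\infty,0]$, it equals $(\vt^{\rm a},V^{\rm a})$ there. So it takes the prescribed data and solves the unforced problem for $\tau\ge0$, where the equation also shows that it is locally Lipschitz in $y$.

Return to the original variable $\tau$. On the initial curve, differentiating $\vt=1-e^{-\tau_0}$ gives $\vt_y=(1-Z)\tau_0'$, which equals $H_X$ by \eqref{slope}. By \eqref{constraint}, $\vt_y=H_X$ for all $\tau\ge\tau_0(y)$. This region corresponds to $t\ge1$, so Lemmas~\ref{l:back} and~\ref{l:ext} give the cavitating motion and (3). Since $t$ is comparable to $e^\tau$, estimate (2) follows from \eqref{qbound}, \eqref{delay}, \eqref{speed} and \eqref{chain}.

For (1), note that
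\[
\chi_\tau=-e^\tau Z=O(\eps e^{(1-\theta)\tau}),\qquad
\chi_y=-e^\tau H_X=O(\eps e^{(1-\theta)\tau}),
\]
and $\chi=O(\eps)$ initially. If $\theta<1$, integration gives $|\chi|\le C\eps t^{1-\theta}$. If $\theta>1$, the first bound shows that $\chi$ converges at the stated rate as $\tau\to\infty$, and the second shows that its limit $t_*$ is independent of $y$.

Finally, let $(\tilde\vt,\tilde V)$ be another locally Lipschitz solution with the same data. By continuity it remains small for a short time beyond the last time at which the two solutions agree. On that interval the difference satisfies \eqref{lyap}, with $|F|$ bounded by a multiple of $|V-\tilde V|+|\vt-\tilde\vt|$, and $|g|$ by a small multiple of the same quantity at $Y$. Add $\|\vt-\tilde\vt\|^2$ and a small multiple of $|(\vt-\tilde\vt)(\tau,Y)|^2$ to $\cE$. The boundary values of $V-\tilde V$ are absorbed on the left, and Gronwall's inequality shows that the solutions continue to agree.
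\end{proof}

\begin{remark}
For $\theta=0$ the theorem gives Lyapunov stability under perturbations that need not decay in space, such as a small change of the stretch at infinity. For $\theta>1$ the shift $t_*$ cannot be omitted, since time translates of $\bar w$ are solutions.
\end{remark}

\section{Cavitation from nonuniform states}\label{s:nuc}

The instant at which a cavity opens corresponds to $\tau=-\infty$. Proposition~\ref{p:forced} holds on the whole line, so it applies to this situation as well.

\begin{theorem}\label{th:nuc}
Assume {\rm(H1)--(H2)}. Let $w^+$ describe a smooth radial solution of \eqref{full} for $t_0\le t\le t_1$, and suppose that its central stretch $\lambda=w_R^+(0,t_0)$ belongs to $\cC$. Let $(\varphi,\sigma)$ be any cavitating wave with this stretch.

Then, for some $h>0$, there is a cavitating motion $w$ on $(t_0,t_0+h]$ that equals $w^+$ ahead of its front and satisfies
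\[
r(t)=\sigma(t-t_0)+O((t-t_0)^2),\qquad w(0,t)=\varphi(0)(t-t_0)+O((t-t_0)^2).
\]
It is an entropy solution of \eqref{full} with the same data as $w^+$ at $t_0$, and it dissipates energy strictly.
\end{theorem}

\begin{proof}
Take $t_0=0$. Since $w^+(0,t)=0$, the function $w^+-\lambda R$ and its first derivatives vanish at $(0,0)$. For small $h$, the rescaled solution $w^h=h^{-1}w^+(hR,ht)$ therefore satisfies
\[
|\partial_R^i\partial_t^l(w^h-\lambda R)|\le Ch\,t^{2-i-l}\qquad(i+l\le5,\ \ 0<t\le2,\ \ R\le2\sigma t).
\]
Define $q$ by \eqref{qdef} with $w^h$ in place of $w^+$, multiplied by a cutoff equal to $1$ for $t\le1$ and to $0$ for $t\ge2$. Then \eqref{qbound} holds with $\eps=Ch$ and $m=\min(1,e^\tau)$.

Apply Proposition~\ref{p:forced} with $\tau_0=0$ and no sources. With \eqref{theta}, it gives a solution of \eqref{sys}--\eqref{bc} satisfying $|\vt|+|V|\le Ch\,m(\tau)$. The function $\vt_y-H_X$ is bounded on $\R$ and satisfies \eqref{constraint}, so it vanishes. Lemma~\ref{l:back} gives a cavitating motion for $0<t\le1$ that agrees with $w^h$ ahead of the front. Its delay is $\chi=-e^\tau\vt=O(ht^2)$, and undoing the scaling gives the stated expansions.

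As $t\to0$, the region behind the front has volume $O(t^d)$. In it the velocity is bounded, $w=O(t)$, and the integrals of the energy and of the stress are $O(t^d)$, by the bounds in the proof of Lemma~\ref{l:back}. Hence the weak formulation and the entropy inequality hold down to $t=0$ with the data of $w^+$.
\end{proof}

\begin{corollary}\label{c:open}
The set $\cC$ is open. Under the hypotheses of Theorem~\ref{th:nuc}, there is a continuum of entropy solutions on a common time interval with the same data as $w^+$ at $t_0$.
\end{corollary}

\begin{proof}
Let $\lambda'$ be close to $\lambda\in\cC$. Apply Proposition~\ref{p:forced} with $q=(\lambda'-\lambda)R\,\zeta(R/t)$, $m\equiv1$, $\tau_0=0$ and no sources. As $q$ is homogeneous of degree one, $H$ and $B$ do not depend on $\tau$. By uniqueness, neither does the solution. Lemma~\ref{l:back} then gives a self-similar cavitating motion with stretch $\lambda'$. The condition $\bar c>s$ is equivalent to $\varphi^{2n}T_v>s^{2d}$, which holds uniformly on $[0,\sigma]$ and so persists. Thus $\lambda'\in\cC$.

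For the second claim, repeat the proof of Theorem~\ref{th:nuc} from a later time $t_0'$, keeping the same reference wave. Now \eqref{qbound} holds with $m\equiv1$ and $\eps=C(h+t_0'-t_0)$. So for every $t_0'$ close to $t_0$ there is a solution that follows $w^+$ until $t_0'$ and then cavitates, with lifespan $h$ independent of $t_0'$. Different values of $t_0'$ give different solutions.
\end{proof}

For strongly elliptic materials, such as the neo-Hookean ones, smooth data have smooth local solutions \cite{HKM}. Corollary~\ref{c:open} then says that uniqueness of entropy solutions fails for all smooth radial data with central stretch in $\cC$. This is an open condition in the $C^1$ topology.

\section{Discussion and open problems}\label{s:disc}

Within the class of radial motions, cavitating waves cannot be dismissed as unstable, nor as artifacts of uniform data. A criterion that excludes them has to rest on something else, for instance the energy needed to create the cavity \cite{GT}. The argument used only that the velocity behind the front is positive, that this region is subsonic, and that the radial stress behaves regularly at infinite hoop strain. This is why no restriction on the size of the wave appears.

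We have not treated nonradial perturbations. These couple to shear waves, which may be slower than the front, and a single scalar delay no longer describes the motion. Even spectral stability is open in that setting, as is cavitation from a state whose central strain is not isotropic.

Our constants depend on the wave and need not remain uniform as the shock becomes weak, since then $\gamma(Y)\to0$. It would be interesting to describe that limit, and to decide whether there are real eigenvalues in $[-(d-1)/2,0)$, which bears on the optimal value of $\delta$.

Finally, Theorem~\ref{th:main} is local. A body containing a small void and released under a large stretch starts far from self-similar form, and may develop several shocks. Whether it converges to a cavitating wave is not decided by the present method.

\appendix

\section{Solvability of the linear problem}\label{app:lin}

We prove Proposition~\ref{p:lin}(2). The method is standard, but we give it because $A$ is only measurable in $y$.

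Suppose first that $A$ has bounded $\tau$-derivatives of all orders, and that $F$ and $g$ are smooth and compactly supported in $\tau$, with $F$ taking values in $L^2(0,Y)$. For $h>0$, replace $U_\tau$ in \eqref{lin} by $(U-U^-)/h$, where $U^-(\tau)=U(\tau-h)$. At each $\tau$ this is a two-point boundary value problem for a $2\times2$ linear system in $y$. Its homogeneous version has only the zero solution, since multiplication by $\omega U$ gives
\[
\int\omega\big(h^{-1}U\cdot AU+U\cdot A_0U+n\rho Z^2\big)\dd y+\beta\omega(Y)Z(Y)^2=0 .
\]
It is therefore uniquely solvable. Proceeding step by step, we obtain a solution that vanishes for large negative $\tau$ and is smooth in $\tau$ with values in $H^1(0,Y)$.

Multiply the difference equation by $e^{-L\tau}\omega U$, integrate over $(-\infty,\tau_1]\times(0,Y)$, and use
\[
2U\cdot A(U-U^-)\ge U\cdot AU-U^-\cdot AU^- .
\]
For $L$ large and $Lh\le1$, the difference term controls a fixed multiple of $L\iint e^{-L\tau}|U|^2$, and the boundary term is treated as in \eqref{E}. This bounds $U$ uniformly in $h$. The same argument applies to $\partial_\tau^iU$. The commutators involve difference quotients of derivatives of order less than $i$. In the weighted norm they are bounded by derivatives of order at most $i$, so they are absorbed for large $L$. The equation then bounds $\partial_\tau^iU_y$. Letting $h\to0$ along a subsequence, we obtain a solution of \eqref{lin} that is smooth in $\tau$ with values in $H^1(0,Y)$ and vanishes for large negative $\tau$.

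Its derivatives $U_\tau$ and $U_{\tau\tau}$ solve \eqref{lin} with boundary sources $g_\tau$ and $g_{\tau\tau}$, and interior sources
\[
F_\tau-A_\tau U_\tau,\qquad F_{\tau\tau}-2A_\tau U_{\tau\tau}-A_{\tau\tau}U_\tau .
\]
Take all norms over $(-\infty,\tau_1]$, where they are finite. By \eqref{sob}, the terms containing derivatives of $A$ have $L^2$ norm at most $C\eta\,m(\tau)N_2(U)$. Apply Proposition~\ref{p:lin}(1) to $U$, $U_\tau$ and $U_{\tau\tau}$, and recover $U_y$ and $U_{\tau y}$ from the equation. This gives
\[
N_2(U)\le C\sum_{i\le2}N(\partial_\tau^iF,\partial_\tau^ig)+C\eta\,N_2(U).
\]
For small $\eta$ we obtain \eqref{high}, uniformly in $\tau_1$.

For general $A,F,g$, mollify in $\tau$ and cut off $F$ and $g$ on larger and larger intervals. Mollification preserves the assumptions on $A$. Since $|(\log m)'|\le2$, the right side of \eqref{high} increases by at most a fixed factor. A weak limit of the resulting solutions solves \eqref{lin} and satisfies \eqref{high}. \qed

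\end{document}
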